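\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\vv}{\mathbf v}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{theo}{Theorem}

\title{Nearly K\"ahler six-manifolds of maximal symmetry rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all effective actions of a three-torus on a closed six-manifold that preserve a strict nearly K\"ahler structure. They correspond to the finite sets of primitive vectors of $\Z^3$ which span $\R^3$ and add up to zero. The simply connected manifolds that occur are the connected sums of $k$ copies of $S^2\times S^4$ and $k+1$ copies of $S^3\times S^3$, and for $k\ge1$ each carries infinitely many such structures. This disproves a conjecture of Moroianu and Nagy and gives infinitely many cones with holonomy $G_2$. The metrics come from a Minkowski problem of order five for convex bodies in $\R^3$.
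\end{abstract}

\section*{Introduction}

An almost Hermitian manifold is nearly K\"ahler if $(\nabla_XJ)X=0$ for all $X$. Gray \cite{Gr} discovered the particular role of dimension six, and Nagy \cite{Na} showed that six-manifolds are among the few building blocks of the general theory. In this dimension a strict (that is, non-K\"ahler) structure is, after scaling, an $SU(3)$-structure satisfying
\[ d\omega=3\psi^+,\qquad d\psi^-=-2\,\omega\wedge\omega . \]
This is what \emph{nearly K\"ahler} will mean below. The metric has $\mathrm{Ric}=5g$, and the holonomy of its cone lies in $G_2$ \cite{Ba}.

Butruille \cite{Bu} classified the homogeneous examples. Up to coverings they are $S^6$, $S^3\times S^3$, $\C P^3$ and the flag manifold, each with one structure. He also recorded the conjecture that all compact examples are 3-symmetric. Later work has tried to weaken transitivity. Cort\'es and V\'asquez \cite{CV} studied locally homogeneous quotients, and Podest\`a and Spiro \cite{PS} actions of cohomogeneity one. Foscolo and Haskins \cite{FH} then found an inhomogeneous structure on each of $S^6$ and $S^3\times S^3$. In cohomogeneity two there is a local theory \cite{Ma}. To our knowledge these six structures, on four manifolds, have remained the only compact simply connected examples; see also \cite[\S10]{FHN}.

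Another way to weaken the hypothesis is to keep only a torus. Moroianu and Nagy \cite{MN} proved that the automorphism group has rank at most three, and called the structure \emph{toric} when the rank is three. They reduced the local problem to an equation of Monge--Amp\`ere type and proposed the following.

\begin{conj}[Moroianu and Nagy]\label{cMN}
The 3-symmetric $S^3\times S^3$ is the only compact toric nearly K\"ahler manifold.
\end{conj}

Dixon \cite{Di}, using the toric $G_2$ geometry of Madsen and Swann \cite{MS}, showed that in the compact case the orbit space is a three-sphere, with finitely many and at least four non-free orbits. We decide exactly which configurations of such orbits occur.

Let $T=\R^3/\Lambda$. A finite set $\vv\subset\Lambda$ is \emph{balanced} if its elements are primitive, span $\R^3$ and have sum zero. Remove from $S^3$ one ball for each $v\in\vv$, and take the principal $T$-bundle whose Chern class on the corresponding boundary sphere is $v$. Fill each boundary component with $T\times_{S^1_v}D^4$, where the circle $S^1_v$ generated by $v$ acts on $D^4\subset\C^2$ with weights $(1,-1)$. We call the resulting closed $T$-manifold $M(\vv)$. Let $\mathcal V(\vv)$ be the sum of $|\det(v,v',v'')|$ over the three-element subsets of $\vv$, computed in a basis of $\Lambda$.

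\begin{theo}\label{main}
A closed connected six-manifold with an effective action of $T$ has an invariant nearly K\"ahler structure if and only if it is equivariantly diffeomorphic to $M(\vv)$ for a balanced set $\vv$. On $M(\vv)$ the structure can be chosen so that $c^{-1}\le \mathcal V(\vv)\Vol(M(\vv))\le c$, with a universal constant $c$.
\end{theo}

Computing the topology of $M(\vv)$, we obtain the toric counterpart of Butruille's list.

\begin{theo}\label{top}
The closed simply connected six-manifolds with a toric nearly K\"ahler structure are exactly
\[ \#_k(S^2\times S^4)\ \#\ \#_{k+1}(S^3\times S^3),\qquad k\ge0 . \]
For each $k\ge1$ there is a sequence of such structures with volumes tending to zero. In particular Conjecture \ref{cMN} is false, and there are infinitely many diffeomorphism types of compact simply connected nearly K\"ahler six-manifolds.
\end{theo}

By \cite{Ba}, the cones over all these manifolds have holonomy exactly $G_2$.

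Here is the idea. After a Legendre transform, half of the orbit space becomes a convex body $K$, and the equation becomes a singular Dirichlet problem on $K$ of the kind studied by Cheng and Yau \cite{CY}. Its characteristic exponents at the boundary are $0$ and $5$. The coefficient of order five is a density $\nu$ on the sphere of normal directions, which we call the charge of $K$. Where $\nu$ vanishes, the two halves fit together smoothly. A point mass of $\nu$ produces a Gibbons--Hawking centre \cite{GH}, that is, a non-free orbit. We must therefore find a body with a prescribed atomic charge. As in Minkowski's problem for the surface area measure, the only obstruction turns out to be that the charge must have its barycentre at the origin.

Section 1 rewrites the local theory in terms of support functions. Section 2 introduces the charge and characterises ellipsoids by it. Section 3 contains estimates that depend only on the sign of the charge. In Section 4 we prescribe smooth charges by a degree argument, and in Section 5 we let them concentrate. Section 6 proves the necessary conditions and completes both proofs.

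Theorem \ref{main} classifies the actions, but not the metrics. Our method gives no uniqueness, even when $\vv$ has four elements, and we leave the following open.

\begin{conj}
The invariant nearly K\"ahler metric on $M(\vv)$ is unique up to isometry.
\end{conj}

\section{Preliminaries: toric structures and support functions}

Let $\xi_1,\xi_2,\xi_3$ be the vector fields generated by the standard basis of $\R^3$ on a toric nearly K\"ahler manifold. Put $x_3=\omega(\xi_1,\xi_2)$ and cyclically, and
\[ \ep=\psi^-(\xi_1,\xi_2,\xi_3),\qquad C_{ij}=g(\xi_i,\xi_j),\qquad G=\cof C-x\otimes x . \]
By \cite[\S\S3--4]{MN} we have $\psi^+(\xi_1,\xi_2,\xi_3)=0$, $dx_3=3\psi^+(\xi_1,\xi_2,\cdot)$ and $d\ep=4\omega(\sum x_i\xi_i,\cdot)$. Linear algebra then gives
\begin{equation}\label{gram}
\begin{gathered}
\det C=\ep^2+C(x,x),\\
\langle dx_i,dx_j\rangle=9G_{ij},\qquad \langle dx_i,d\ep\rangle=-12\ep x_i,\qquad |d\ep|^2=16\,C(x,x).
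\end{gathered}
\end{equation}

Conversely, let $u(y)<0$ be a function on a convex domain of $\R^3$ with $D^2u>0$. Define
\[ s=\tfrac38\ep^2=-u,\qquad x=Du,\qquad C=(D^2u)^{-1}. \]
The first equation of (\ref{gram}) becomes
\begin{equation}\label{MA}
\ep^2\det D^2u+(\cof D^2u)(Du,Du)=1 .
\end{equation}
For the convex function $w=-s^{5/8}$ this reads
\begin{equation}\label{MAw}
\det D^2w=c_0|w|^{-17/5},\qquad c_0=\tfrac38\left(\tfrac58\right)^3 .
\end{equation}
The Legendre transform of $u$ is the potential of Moroianu and Nagy, and their construction takes the following form. Products of vector-valued forms include the wedge product.

\begin{prop}[{\cite[\S5]{MN}, \cite[\S2]{Di}}]\label{local}
Let $u$ solve (\ref{MA}), and take either sign for $\ep$. The $\R^3$-valued form $F=\frac{2}{9}\ep^{-3}G\,(dx\times dx)$ is closed. If $\vartheta$ is a connection with curvature $F$ on a principal $T$-bundle and $\gamma=-dx/(3\ep)$, then
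\[ \omega=\tfrac12x\cdot(\vartheta\times\vartheta+\gamma\times\gamma)+\vartheta\cdot C\gamma,\qquad
\psi^++i\psi^-=i\ep\bigwedge_j(\vartheta^j+i\gamma^j) \]
is a toric nearly K\"ahler structure with the given $x,\ep,C$.
\end{prop}

The metric is $g=C(\theta,\theta)+g_B$, where $\theta=\vartheta+C^{-1}(x\times\gamma)$ and $g_B^{-1}=9G$ in the coordinates $x$. The volume element is $|\vartheta^{123}\,dx|/(27|\ep|)$. Let $\Delta=\dv\operatorname{grad}$ be the Laplacian of $g$.

\begin{lemm}\label{lap}
Let $\phi=x\cdot y-s/2$ and $a\in\R^3$. Then
\[ \Delta x=-24x,\qquad \Delta\phi=168s-24\phi,\qquad \Delta\, C(a,a)\ge-10\,C(a,a). \]
\end{lemm}

\begin{proof}
Use the coordinates $x$. Then $\Delta=9\ep\,\partial_i\,\ep^{-1}G_{ij}\partial_j$ on invariant functions, and $dF=0$ says that $\ep^{-3}G$ is divergence free. Since $\partial s=-Cx$ and $GCx=\ep^2x$, we get $\Delta=9G_{ij}\partial_i\partial_j-24x_i\partial_i$ and $\Delta s=12C(x,x)-27\ep^2$. The function $x\cdot y+s$ has gradient $y$ and Hessian $C$, so its Laplacian is $27\ep^2+18C(x,x)-24x\cdot y$. This gives the two identities. The inequality is Bochner's formula for a Killing field.
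\end{proof}

Suppose now that the sets $K_s=\{u\le-s\}$ are compact for $s>0$. They shrink to a point, the \emph{centre}, as $s$ increases to the \emph{depth} $s_*=-\min u$. Let $h(s,n)$, $n\in S^2$, be the support function of $K_s$. Away from the centre we use $(s,n)$ or $(\ep,n)$ as coordinates, so that $\partial_s=\frac4{3\ep}\partial_\ep$. From now on $\nabla$, $\dv$, $dA$ and the partial differential $d'$ refer to the unit sphere. Set
\begin{gather*}
\ell=-h_s,\qquad z=\ell_s/\ell,\qquad N=1+\ep^2z,\qquad e=\ell n+\nabla\ell,\\
W=\nabla^2h+hI,\qquad Q=\nabla^2\ell+\ell I .
\end{gather*}
We also view $W$ as a form on $\R^3$ with kernel $n$. Then $y=hn+\nabla h$, $x=n/\ell$ and $dy=W\,dn-e\,ds$. From $dy=C\,dx$ we find
\begin{equation}\label{C}
C=z^{-1}e\otimes e+\ell W,\qquad Cx=e/z,\qquad \det C=\ell^4\det W/z .
\end{equation}
Thus $z>0$, and (\ref{MA}) is equivalent to
\begin{equation}\label{MAh}
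\ell^4\det W=N .
\end{equation}
Moreover $\det D^2u=z/N$, and (\ref{gram}) gives
\begin{equation}\label{gB}
g_B=z\,g_0,\qquad g_0=\frac{d\ep^2}{16}+\frac{W}{9\ell N}.
\end{equation}
It follows that $\Delta=9\ell^3z^{-1}\D$, where
\[ \D f=\dv(\ell^2\cof W\,\nabla f)+\tfrac{16}9(\ell^{-3}f_\ep)_\ep . \]
The next lemma turns (\ref{MAh}) into an elliptic system with no singularity at $\ep=0$.

\begin{lemm}\label{system}
The function $\Gamma=N\tr(W^{-1}Q)$ equals $\frac43z+4\ep^2z^2-\frac43\ep z_\ep$, and
\begin{gather}
\ell^4\det W+\tfrac{16}9\ell^{-1}h_{\ep\ep}+\tfrac13=0,\label{E1}\\
N\tr(W^{-1}Q)+\tfrac{16}9\ell^{-1}\ell_{\ep\ep}=(5N-\tfrac73)z,\label{E2}\\
\ell^3\D z=\mathcal R:=2N\det(W^{-1}Q)-10z\Gamma+(20N-\tfrac83)z^2.\label{E3}
\end{gather}
\end{lemm}

\begin{proof}
We have $h_\ep=-\frac34\ep\ell$ and $\ell_\ep=\frac34\ep z\ell$. Hence $h_{\ep\ep}=-\frac9{16}\ell(N+\frac13)$, which is (\ref{E1}). Let $S=\det W=\ell^{-4}N$. Since $W_s=-Q$, we get $S_s=-\ell^{-4}\Gamma$ and $\Gamma=4zN-N_s$, the stated value. Adding $\frac{16}9\ell_{\ep\ep}/\ell=\frac43(z+\ep z_\ep)+\ep^2z^2$ gives (\ref{E2}).

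Differentiate $S$ once more, using $\ell_s=z\ell$ and $\dv\cof W=0$:
\[ \dv(\ell^2\cof W\,\nabla z)=2\ell\det Q-\ell(S_{ss}-zS_s)=2\ell\det Q+\ell^{-3}(\Gamma_s-5z\Gamma). \]
Here $\Gamma_s=\frac{32}3(z^2+\ep zz_\ep)-\frac{16}9z_{\ep\ep}$. Add $\frac{16}9(\ell^{-3}z_\ep)_\ep=\ell^{-3}(\frac{16}9z_{\ep\ep}-4\ep zz_\ep)$, and express $\ep z_\ep$ through $\Gamma$, to obtain (\ref{E3}).
\end{proof}

The eigenvalues of $W^{-1}Q$ are real, so $2N\det(W^{-1}Q)\le\Gamma^2/(2N)$. Therefore
\begin{equation}\label{super}
\ell^3\dv(\ell^2\cof W\,\nabla z)+\tfrac{16}9z_{\ep\ep}\le\Phi(\ep,z,z_\ep),
\end{equation}
where $\Phi=4\ep zz_\ep+\Gamma^2/(2N)-10z\Gamma+(20N-\frac83)z^2$ is a universal function with $\Phi(\ep,0,0)=0$. The defect in (\ref{super}) is $N/2$ times the squared difference of the two eigenvalues.

Finally we remove the singularity of $\vartheta$ along $\ep=0$.

\begin{lemm}\label{conn}
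Let $\Theta=e\times dy/(3\ep)$ and $\theta'=\vartheta-\Theta$. Then
\begin{gather*}
\theta=\theta'+\frac{\ep z}{3N}\,e\times d'y,\qquad
\omega=\tfrac12x\cdot(\theta'\times\theta')+\tfrac14(e\cdot\theta')\wedge d\ep-\frac{z}{9\ell^3}\,dA,\\
F':=F-d\Theta=\frac{4(z_\ep-3\ep z^2)}{9\ell^4}\,n\,dA-\tfrac14d\ep\wedge\big((ze+\ell\nabla z)\times d'y+d'e\times e\big).
\end{gather*}
\end{lemm}

\begin{proof}
By (\ref{C}), $C^{-1}(x\times dx)=(Cx\times dy)/\det C=e\times dy/N$, which gives $\theta$. For $\omega$, substitute $\vartheta=\theta'+\Theta$ and use
\begin{gather*}
\Theta\times x=\frac{d'y}{3\ep},\qquad \tfrac12x\cdot(\gamma\times\gamma)=\frac{dA}{9\ep^2\ell^3},\\
x\cdot(\Theta\times\Theta)=-\Theta\cdot C\gamma=\frac{2\ell\det W}{9\ep^2}\,dA .
\end{gather*}
Next, $\cof C\,(dx\times dx)=dy\times dy$ gives
\[ F=\frac{4z}{9\ep\ell^4}\,n\,dA-\frac1{3\ep^2}\,d\ep\wedge e\times d'y . \]
The last term cancels against $d\Theta$. What remains of $d\Theta$ is $de\times dy/(3\ep)$, and
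\[ de\times dy=\ell^{-4}\Gamma\,n\,dA+ds\wedge(e_s\times d'y+d'e\times e),\qquad e_s=ze+\ell\nabla z .\qedhere \]
\end{proof}

\section{Caps and their charges: the case of the ellipsoids}

In Sections 2 to 4 we take $\ep\ge0$, except when functions are extended by reflection.

\begin{defi}
A \emph{cap} is a solution $u$ of (\ref{MA}) on a convex body $K$, continuous on $K$ and zero on $\partial K$, smooth with $D^2u>0$ inside, and with the following boundary behaviour. The function $h$ is smooth in $(\ep,n)$ up to $\ep=0$, where $h_\ep=h_{\ep\ep\ep}=0$ and $W,\ell,z$ are positive. Its \emph{charge} and its \emph{energy} are
\[ \nu=-\tfrac49\ell^{-4}z_\ep\big|_{\ep=0}=\tfrac8{81}\ell^{-5}\partial_\ep^5h\big|_{\ep=0},\qquad E=\int_K\frac{\det D^2u}{\ep}\,dy . \]
\end{defi}

On $\ep=0$ we have $\det W=\ell^{-4}$ and $F'=-\nu\,n\,dA$. Volume preserving affine maps take caps to caps and preserve $s,z,E$. Dilating $K$ by $\lambda$ multiplies $s,z,E$ by $\lambda^{3/2},\lambda^{-3/2},\lambda^{3/4}$ respectively. The comparison principle holds for (\ref{MAw}), so a cap is determined by $K$.

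\begin{lemm}\label{noether}
Every cap satisfies, at $\ep=0$,
\[ \int\nu\,n\,dA=0,\qquad \int\nu\,n\otimes y\,dA=\tfrac29E\,I . \]
In particular $\int\nu h\,dA=\frac23E$.
\end{lemm}

\begin{proof}
Let $\Omega=Du(K_s)$, and write $\ep'$ for the variable value of $\ep$ on $\Omega$. The vector area element of $\partial\Omega$ is $\ell^{-3}e\,dA$, and $Ge=\ep^2zx$. As $\ep'^{-3}G$ is divergence free,
\[ \int\ell^{-4}z\,n\,dA=0,\qquad \int\ell^{-4}z\,n\otimes y\,dA=\ep\int_\Omega\ep'^{-3}GC\,dx . \]
Now $GC=(\ep'^2+C(x,x))I-x\otimes Cx$ and $\ep'^{-3}Cx=\frac34\partial(1/\ep'-1/\ep)$. After an integration by parts the right side becomes
\[ \Big(\tfrac32|\Omega|-\tfrac12\ep\int_\Omega dx/\ep'\Big)I,\qquad |\Omega|=\tfrac13\int\ell^{-3}dA . \]
Differentiate at $\ep=0$, where $\ell_\ep$ and $y_\ep$ vanish.
\end{proof}

\begin{lemm}\label{radial}
There is a radial cap of each depth. For it, $z/(N\ep)$ is strictly decreasing in $s$. The function $\zeta=(sz)_s$ is positive, satisfies $\zeta_\ep(0)<0$, and is comparable to $(s_*-s)^{-2}$ near the centre.
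\end{lemm}

\begin{proof}
Near the centre, solve $w'(r)^3=3c_0\int_0^r|w|^{-17/5}t^2dt$ with given $w(0)<0$ by contraction. The solution is smooth by elliptic regularity. Write $h=R(s)$, $m=\ell/R$, $p=sz$ and $q=sm$. Then $\Gamma=2Nm$, and the equation becomes
\[ sp_s=(\tfrac38+p)(4p-2q),\qquad sq_s=q(1+p+q). \]
Near the centre $z\sim m\sim\frac12(s_*-s)^{-1}$, so $2p>q>0$. This persists as $s$ decreases, because $(2p-q)_s<0$ wherever $2p=q>0$. Hence $p$ and $q$ decrease to $0$ as $s\to0$.

The origin is a node with the non-resonant eigenvalues $1$ and $\frac32$. By Poincar\'e's linearisation theorem, $p$ and $q$ are convergent power series in $\ep^2$ and $\ep^3$. So $z$ and $m$ are analytic in $\ep$. Since $(\log m)_s=m+z$, we have $m(0)>0$, and $z(0)=\frac32m(0)$. We have obtained a cap.

The system gives $\zeta=p_s>0$, its growth at the centre, and $s\,\partial_s\log(z/N\ep)=-3q/(4p)<0$. Lastly $\nu>0$ by Lemma \ref{noether}, so $\zeta_\ep(0)=\frac32z_\ep(0)<0$.
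\end{proof}

The next two results provide the starting point of the degree argument.

\begin{prop}\label{rigid}
If the charge of a cap is $\kappa\det W$ for a constant $\kappa$, then $K$ is an ellipsoid.
\end{prop}

\begin{proof}
The hypothesis means that $z_\ep=-\frac94\kappa$ at $\ep=0$. Lemma \ref{noether} gives $\kappa=2E/(9|K|)$.

Let $z^\lambda(s)=\lambda z^1(\lambda s)$ belong to the radial cap of depth $1/\lambda$. The function $z$ has a positive lower bound and tends to infinity at the centre. So there is a largest $\lambda\in(0,1/s_*]$ with $z^\lambda\le z$ on $[0,s_*)\times S^2$. We mark the quantities of this radial cap with a bar.

Put $a(s)=|K_s|$ and $m=-a'/(3a)$. Then $-a'=\int\ell\det W$ and
\[ -a''=\int z\ell\det W-\int\ell\,\tr(\cof W\,Q). \]
By Minkowski's quadratic inequality \cite[Ch.~7]{Sc}, the last integral is at most $2a'^2/(3a)$. Hence
\begin{equation}\label{ricc}
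m'\ge\bar zm+m^2 ,
\end{equation}
and equality at some $s$ forces $z(s,\cdot)\equiv\bar z(s)$. At $s=0$ we have $\tr(W^{-1}Q)=\frac43z$. By the symmetry of mixed volumes,
\[ -a'(0)=\tfrac12\int h\tr(\cof W\,Q)=\tfrac23\int zh\det W\ge2\bar z(0)a(0), \]
the origin being taken inside $K$. So $m(0)\ge\bar m(0)$. Since $\bar m$ gives equality in (\ref{ricc}), the function $\bar\ell\,(1/\bar m-1/m)$ is nonnegative and nondecreasing.

Suppose that $\lambda<1/s_*$. Then $z$ touches $\bar z$ somewhere. It cannot do so at $s>0$: the strong maximum principle for (\ref{super}) would give $z\equiv\bar z$, whereas $\bar z$ is bounded on $[0,s_*]$. So it touches at $s=0$, and $\kappa\le\bar\kappa$.

On the other hand $m\ge\bar m$ gives $a/a(0)\le\bar a/\bar a(0)$, strictly near $s_*$. As $z/N$ increases with $z$, and $\bar z/(\bar N\ep)$ strictly decreases with $s$,
\[ \frac E{|K|}\ge\int\frac{\bar z}{\bar N\ep}\,\frac{-a'}{a(0)}\,ds>\int\frac{\bar z}{\bar N\ep}\,\frac{-\bar a'}{\bar a(0)}\,ds=\frac{\bar E}{|\bar K|}. \]
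Thus $\kappa>\bar\kappa$, a contradiction.

Therefore $\lambda=1/s_*$. The nondecreasing function above is at most $\bar R$, which tends to $0$ at the centre, so it vanishes. Then (\ref{ricc}) is an equality and $z\equiv\bar z$. Integrating twice in $s$ shows that the $K_s$ are homothetic. Their shape tends to that of an ellipsoid as $s\to s_*$, so $K$ is an ellipsoid.
\end{proof}

\begin{lemm}\label{infin}
Let $\dot u$ solve the linearisation of (\ref{MA}) at a radial cap. Assume that $\dot h$ is $C^6$ up to $\ep=0$, with $\dot h_\ep=\dot h_{\ep\ep\ep}=0$ there. If $\dot z_\ep|_{\ep=0}$ is a sum of spherical harmonics of degrees one and two, then it vanishes, and $\dot u$ comes from an infinitesimal volume preserving affine map.
\end{lemm}

\begin{proof}
We may assume that $\dot u$ is a radial function times a spherical harmonic $H$ of degree $j$. For given $H$, the solutions regular at the centre form a space of dimension at most one. For $j=1,2$ they come from volume preserving affine maps and have $\dot z=0$. For $j=0$ they come from dilations, so $\dot z$ is a multiple of $\zeta$, and the multiple is zero because $\zeta_\ep(0)\ne0$.

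Let $j\ge3$. The defect in (\ref{super}) is quadratic, so $\dot z$ and $\zeta$ both solve the linearisation of the equality in (\ref{super}). Writing $\dot z=q(\ep)\zeta H$, we get $(a_1q')'=a_2q$ with $a_1,a_2>0$. The condition $\dot z_\ep(0)=0$ gives $q'(0)=-q(0)\zeta_\ep(0)/\zeta(0)$, so $|q|$ is nondecreasing. Near the centre $\dot u=O(R^j)$ and $\dot h=-\ell\dot u$, whence $\dot z=O(R^{j-4})$ and $q=O(R^j)$. Thus $\dot z=0$.

At $\ep=0$ the variations of $\tr(W^{-1}Q)$ and of $\ell^4\det W$ now vanish. With $\mu=2-j(j+1)$, this says that $\mu(\dot\ell/\ell-\dot h/R)=0$ and $4\dot\ell/\ell+\mu\dot h/R=0$. As $\mu\ne0,-4$, we get $\dot h=\dot\ell=0$ at $\ep=0$. Together with $\dot z=0$ this gives $\dot h\equiv0$.
\end{proof}

\section{Nonnegative charges: a priori estimates}

We extend $h,\ell,z$ evenly to the collar $\mathcal C=\{\frac38\ep^2\le s_*/100\}\times S^2$. The extensions of $h$ and $\ell$ are $C^4$ and $C^2$, while $z$ has a corner. In the sense of distributions, (\ref{E3}) becomes
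\begin{equation}\label{weak}
\D z=\ell^{-3}\mathcal R-8\ell\nu\,\delta_{\{\ep=0\}} .
\end{equation}
We write $a\asymp b$ when $a/b$ lies between positive constants.

\begin{prop}\label{est}
Consider caps with $\nu\ge0$ and centre at the origin, whose inradius and diameter lie between two fixed positive constants. The following bounds are uniform.
\begin{enumerate}
\item[(i)] $s_*\asymp1$. On $K_\eta$, for fixed $\eta>0$, all derivatives of $u$ are bounded and $D^2u\ge1/c$.
\item[(ii)] On $\mathcal C$ we have $\ell\asymp1$, $N\asymp1$, $W\asymp I$ and $z\ge1/c$.
\item[(iii)] On $\mathcal C$, for all $q<3$ and $p<\infty$, the functions $z,\ell,h$ are bounded in $L^q$, $W^{2,q}$, $W^{3,p}$ respectively. Also $E\asymp1$.
\item[(iv)] Suppose that $\nu=(1-\tau)\det W+\tau f$, with $0\le\tau\le1$ and $f$ bounded in $C^\infty(U)$ for an open set $U\subset S^2$. Then all derivatives of $h,\ell,z$ are locally bounded on $\mathcal C\cap\{\ep\ge0,\ n\in U\}$.
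\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the interior.} Comparison with radial caps gives $s_*\asymp1$. For small $\eta$ the set $K_{\eta/4}$ contains a translate of $K/2$. On it $w$ has constant boundary values, and the right side of (\ref{MAw}) is controlled. The estimates of Alexandrov, Pogorelov, Evans--Krylov and Schauder \cite{GT} bound all derivatives of $w$ on $K_{\eta/2}$, and give $D^2w\asymp I$ there.

If $D^2u$ had no uniform lower bound on $K_\eta$, a limit would have $z\ge0$ with an interior zero. By (\ref{super}) and the strong maximum principle, $z$ would vanish identically. This is impossible near the centre, where $D^2u$ is close to a positive multiple of $D^2w$. This proves (i), and allows us to shrink the collar freely below.

\emph{Step 2: a bound for $C$.} By convexity $x\cdot y\ge s_*-s$. So on the collar $|x|\ge1/c$, $\phi\ge1/c$ and $\phi\ge84s$. Lemma \ref{lap} gives
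\begin{equation}\label{barrier}
\Delta\phi\le-22\phi,\qquad\text{hence}\qquad\Delta\sqrt\phi\le-11\sqrt\phi .
\end{equation}
For a unit vector $a$, the function $q=C(a,a)/\sqrt\phi$ therefore satisfies
\[ \Delta q+\langle d\log\phi,dq\rangle\ge q>0 . \]
At $\ep=0$ we have $\phi_\ep=0$ and $C_\ep=-z_\ep z^{-2}e\otimes e\ge0$, because $\nu\ge0$. By Hopf's lemma, the maximum of $q$ on the half collar is attained at $s=s_*/100$, where (i) applies. So $|C|\le c\sqrt\phi\le c|x|^{1/2}$.

But $|x|\le|C|$ in operator norm, since $|\omega(\xi,\xi')|\le|\xi||\xi'|$. Hence $x$ and $C$ are bounded, and $\ell\asymp1$. By (\ref{C}), $W\le c$ and $\ell^2+|\nabla\ell|^2\le cz$. As $\ell^4\det W=N\ge1$, (ii) follows. In particular $\D$ is uniformly elliptic with bounded coefficients, and $\ep^2z$ and $\ep\nabla\ell$ are bounded.

\emph{Step 3: integrability of $z$.} We have $\Gamma=-\frac43\ep z_\ep+O(z)$ and $\ep^2=(N-1)/z$. So for every $\eta>0$,
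\[ \mathcal R\le\frac{16}9\Big(\frac{N-1}{2N}+\eta\Big)\frac{z_\ep^2}z+c_\eta z^2 . \]
Fix $\beta>0$ with
\begin{equation}\label{beta}
1-\beta>\sup\frac{N-1}{2N}.
\end{equation}
By (ii) we may take $\beta>\frac12$. Since $\nu\ge0$, (\ref{weak}) gives $\D z^\beta\le c_1z\cdot z^\beta$ weakly on $\mathcal C$.

Let $\varphi$ solve $\D\varphi=c_1z\varphi$ with $\varphi=1$ on $\partial\mathcal C$. By (\ref{barrier}), $\D\phi\le-z/c$, so $\exp(-c_2\phi)$ is a subsolution for a large constant $c_2$. Hence $\exp(-c_2\phi)\le\varphi\le1$. The quotient $z^\beta/\varphi$ is a positive supersolution of the divergence form operator whose coefficients are those of $\D$ times $\varphi^2$. Its infimum on any ball of fixed radius is bounded, as $z\le c\ep^{-2}$. The weak Harnack inequality \cite[Thm.~8.18]{GT} bounds $z^\beta$ in $L^p$ for all $p<3$. So $z$ is bounded in $L^q$ for all $q<3\beta$, and in particular for some $q>\frac32$.

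Now $\D x=-\frac83\ell^{-3}zx$. By the De Giorgi--Nash estimate \cite[Thm.~8.24]{GT}, $x$ and hence $\ell$ are bounded in some $C^\alpha$.

\emph{Step 4: second derivatives of $h$.} Equation (\ref{E1}) is not concave, but a partial Legendre transform makes it so (compare \cite{SW}). Extend $h$ and $\ell$ homogeneously of degree one in $n$, and restrict them to a plane $n=(n',1)$. Then (\ref{E1}) keeps its form, with $W=D^2_{n'}h$. Put $y'=D_{n'}h$ and $h^*(\ep,y')=n'\cdot y'-h$. The change of variables is uniformly bi-Lipschitz, since $W\asymp I$ and $\ep\nabla\ell$ is bounded.

The $y'$-block of the Hessian of $h^*$ is $W^{-1}$, and its Schur complement is $-h_{\ep\ep}=\frac9{16}\ell N+\frac3{16}\ell$. Therefore
\[ \det\big(D^2h^*-\tfrac3{16}\ell\,d\ep^2\big)=\tfrac9{16}\ell^5 , \]
and the matrix on the left is bounded and uniformly positive. Taking cube roots gives a concave, uniformly elliptic equation with H\"older dependence on the point. By the Evans--Krylov--Caffarelli estimate \cite[Thms.~6.6, 8.1]{CC}, $h^*$ and hence $h$ are bounded in $C^{2,\alpha}$ for some $\alpha>0$.

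Consequently $N=\ell^4\det W$ is uniformly H\"older, and it equals $1$ on $\ep=0$. On thin collars (\ref{beta}) thus holds for any given $\beta<1$, and Step 3 bounds $z$ in $L^q$ for all $q<3$. The Calder\'on--Zygmund estimate for (\ref{E2}) bounds $\ell$ in $W^{2,q}$, hence in every $W^{1,p}$. The same estimate for the first derivatives of (\ref{E1}) bounds $h$ in $W^{3,p}$. The collar contributes $\frac34\int\ell^{-3}z\,d\ep\,dA$ to $E$, so $E\asymp1$. This proves (iii).

\emph{Step 5: higher derivatives.} We have $|\mathcal R|\le c(z+|\nabla^2\ell|)^2$. Over $U$, the last term of (\ref{weak}) is the $\ep$-derivative of a bounded function. The coefficients of $\D$ are H\"older, so the local $W^{1,p}$ estimate applies. As $\mathcal R$ is bounded in $L^{q/2}$ for all $q<3$, it bounds $z$ in $W^{1,p}$ for all $p<3$, hence in every $L^q$. Then (\ref{E2}) bounds $\ell$ in every $W^{2,q}$, and (\ref{weak}) bounds $z$ in every $W^{1,q}$, hence in $C^\alpha$.

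Now work on $\ep\ge0$, with the Neumann conditions $h_\ep=\ell_\ep=0$ and $z_\ep=-\frac94\ell^4\nu$. Suppose that $(z,\ell,h)$ is bounded in $C^{j,\alpha}\times C^{j,\alpha}\times C^{j+2,\alpha}$. Schauder estimates for (\ref{E2}), (\ref{E1}) and (\ref{E3}), in that order, give the same bound with $j+2$ in place of $j$. This proves (iv).
\end{proof}

By John's lemma and affine invariance, (iii) implies that
\begin{equation}\label{Evol}
E\asymp|K|^{1/4}
\end{equation}
for all caps with $\nu\ge0$, with universal constants.

\section{A Minkowski problem: prescribing a smooth charge}

\begin{prop}\label{smooth}
Let $f>0$ be a smooth function on $S^2$ with $\int f\,n\,dA=0$ and $\int f\,n\otimes n\,dA=\frac13I$. Then there is a cap with charge $f$, whose inradius and diameter lie between universal positive constants.
\end{prop}

We first need a fixed domain. The graph $\{(y,\ep(y))\}\subset\R^4$ of a cap has positive curvature, since $W>0$ and $h_{\ep\ep}<0$. If the origin is inside $K$, it is the radial graph of a function $\rho$ on the closed hemisphere $S^3_+$.

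Fix $\alpha\in(0,1)$. Let $\mathcal X\subset C^{6,\alpha}(S^3_+)$ and $\mathcal Y\subset C^{4,\alpha}(S^3_+)$ consist of the functions whose first and third normal derivatives vanish on the equator. Equivalently, their even extensions are $C^3$. A positive $\rho\in\mathcal X$ whose radial graph has positive curvature determines $K,u,h,\ell,z,W,N,\nu$ by the earlier formulas. Near the equator $(\ep,n)$ are coordinates, and the change of coordinates is $C^3$ after doubling. The function $h$ is $C^{6,\alpha}$, being a partial Legendre transform of a graphing function. Let $\mathcal O\subset\mathcal X$ be the open set of these $\rho$ for which $z>0$ up to the equator.

Let $\mathcal E(\rho)$ be the logarithm of the left side of (\ref{MA}), as a function on $S^3_+$. Near the equator,
\[ \mathcal E=\log\frac N{\ell^4\det W},\qquad \ell=-\frac{4h_\ep}{3\ep},\qquad N=-\frac13-\frac{16h_{\ep\ep}}{9\ell}. \]
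This is a smooth function of the point, the 2-jet of $\rho$ and $\rho_t/t$, where $t$ is the latitude. Neither $W$ nor $N\ell^{-4}$ has a term in $\ep$ or $\ep^3$. Indeed, if $z=z_0+z_1\ep+\cdots$, then $\log N$ and $4\log\ell$ have the same cubic term $z_1\ep^3$. So $\mathcal E:\mathcal O\to\mathcal Y$ is a smooth map. Similarly $\nu$ is a smooth function of the 5-jet of $\rho$ on the equator.

Let $P(K)$ be the traceless symmetric part of $\int f\,n\otimes y\,dA$, taken at $\ep=0$. For $\tau\in[0,1]$ consider the following system, whose unknowns are $\rho\in\mathcal O$, a traceless symmetric matrix $A$ and $b\in\R^3$:
\begin{equation}\label{hom}
\begin{cases}
\mathcal E(\rho)=0,\\
\nu=(1-\tau)\det W+\tau f(n)+\langle Ay+b,n\rangle\quad\text{on the equator},\\
(1-\tau)P(K)=\tau A,\\
\text{the barycentre of $K$ is }0 .
\end{cases}
\end{equation}
The second equation takes values in $C^{1,\alpha}(S^2)$. The Schauder iteration of Step 5 above shows that solutions are smooth up to $\ep=0$, so they are caps.

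\begin{lemm}\label{fred}
At every solution, the linearisation of (\ref{hom}) in $(\rho,A,b)$ is Fredholm of index zero.
\end{lemm}

\begin{proof}
Use the coordinates $(\ep,n)$ of the solution near the equator. There $\dot h$ is a positive multiple of $\dot\rho$, by a factor that preserves $\mathcal X$. The operator $L=-D\mathcal E$ is elliptic inside, and near the equator
\[ L\dot h=\frac{16}{9\ell N}\Big(\dot h_{\ep\ep}-\frac4\ep\dot h_\ep-\frac{15}4\ep z\dot h_\ep\Big)+\tr\big(W^{-1}(\nabla^2\dot h+\dot hI)\big). \]
The linearised boundary equation is a positive multiple of $\partial_\ep^5\dot h$ plus compact terms. There are eight further unknowns and eight further equations. So it suffices to show that $(L,\partial_\ep^5):\mathcal X\to\mathcal Y\times C^{1,\alpha}(S^2)$ is Fredholm of index zero.

For a product metric with Laplacian $\Delta_0$, put $\Delta_a=\Delta_0+a\ep^{-1}\partial_\ep$. Then
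\begin{equation}\label{factor}
\Delta_4\Delta_0\Delta_{-4}=\Delta_0^3 ,
\end{equation}
as one checks on powers of $\ep$ times tangential functions. Factorisations of this kind are used for higher order fractional Laplacians \cite{Ya,CaC}. Let $\mathcal Y'$ be the space of $C^{2,\alpha}$ functions with zero normal derivative. The maps
\[ \mathcal X\xrightarrow{\ \Delta_{-4}\ }\mathcal Y\xrightarrow{\ \Delta_0\ }\mathcal Y'\xrightarrow{\ \Delta_4\ }C^{0,\alpha} \]
are bounded. For $\varphi\in\mathcal X$, the Neumann data of $\varphi,\Delta_0\varphi,\Delta_0^2\varphi$ are $0,0,\partial_\ep^5\varphi$. Three applications of the Schauder estimate now give
\begin{equation}\label{sch}
\|\varphi\|_{6,\alpha}\le c\big(\|L\varphi\|_{4,\alpha}+\|\partial_\ep^5\varphi|_{\ep=0}\|_{1,\alpha}+\|\varphi\|_0\big)
\end{equation}
for $L=\Delta_{-4}$ and compactly supported $\varphi$ on a flat half-space.

Now freeze coefficients, using cut-offs that are even in $\ep$. This extends (\ref{sch}) to every $L:\mathcal X\to\mathcal Y$ which is elliptic inside and which, near the equator, is the sum of $a(\partial_\ep^2-4\ep^{-1}\partial_\ep)$ with $a>0$, a positively elliptic tangential operator, and first order terms, all with smooth coefficients. These operators form a convex set, and for each of them $(L,\partial_\ep^5)$ is semi-Fredholm. So they all have the same index.

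To compute it, give $S^3_+$ a metric that is a product near the equator, and cut off the term $a\ep^{-1}\partial_\ep$ away from the equator. Then (\ref{factor}) holds up to a compact operator. The map $\Delta_0:\mathcal Y\to\mathcal Y'$ has index zero, being the Laplacian on even functions of the double. So has $\Delta_4:\mathcal Y'\to C^{0,\alpha}$: up to a compact term it is a Laplacian on the $SO(5)$-invariant functions of the join $S^2*S^4=S^7$. Finally $(\Delta_0^3,\partial_\ep^5)$ is a composition of three Neumann problems and has index zero. Hence so has $(\Delta_{-4},\partial_\ep^5)$.
\end{proof}

\begin{lemm}\label{compact}
Every solution of (\ref{hom}) has $A=0$, $b=0$ and $P(K)=0$, and its inradius and diameter lie between universal positive constants. The set of solutions with $\tau\in[0,1]$ is compact.
\end{lemm}

\begin{proof}
Integrate the boundary equation against $\langle Ay+b,n\rangle\,dA$. The term in $\nu$ gives zero by Lemma \ref{noether}, and the term in $\det W$ gives zero by the divergence theorem. Using the third equation we find
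\[ 0=(1-\tau)|P|^2+\int\langle Ay+b,n\rangle^2dA . \]
So the flow of $Ay+b$ preserves $K$. It fixes the barycentre and is bounded, whence $b=0$ and $A=0$. Also $P=0$ if $\tau<1$. If $\tau=1$ then $\nu=f$, and $P=0$ by Lemma \ref{noether}. In all cases $\nu>0$.

For a unit vector $a$, the equation $P=0$ gives $\int f\langle y,a\rangle\langle n,a\rangle=\frac13\int fh$. Since $\int f=1$, the left side is at most the width of $K$ in the direction $a$. If $d$ is the direction of a diameter, then
\[ \diam K\ge\int fh\ge\tfrac12\diam K\int f\,|\langle n,d\rangle|\ge\tfrac16\diam K . \]
So all widths are comparable to $r=\diam K$. Lemma \ref{noether} and (\ref{Evol}) now give $r^{3/4}\asymp(1-\tau)r^3+\tau r$, so $r\asymp1$. Proposition \ref{est} bounds $\rho$ in $C^\infty$ and shows that every limit lies in $\mathcal O$.
\end{proof}

\begin{lemm}\label{start}
For $\tau=0$ there is exactly one solution, and the linearisation at it is invertible.
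\end{lemm}

\begin{proof}
By Proposition \ref{rigid}, $K$ is an ellipsoid centred at $0$. The equation $2E=9|K|$ fixes its volume. Write $K=\exp(A_1)K'$, with $K'$ a ball of radius $R$ and $A_1$ traceless symmetric. Then
\[ \langle P(\exp(tA_1)K'),A_1\rangle=R\,\frac d{dt}\int f\,|\exp(tA_1)n|\,dA . \]
This vanishes at $t=0$, and its derivative in $t$ is positive if $A_1\ne0$. So $P(K)=0$ if and only if $K=K'$.

For an element of the kernel, $\dot z_\ep|_{\ep=0}$ is a nonzero constant times $\langle R\dot An+\dot b,n\rangle$. By Lemma \ref{infin}, $\dot A=0$, $\dot b=0$, and the variation is affine and volume preserving. The last equation of (\ref{hom}) excludes translations. The third excludes the remaining directions, by the positivity just noted. Lemma \ref{fred} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
We use Smale's degree modulo two \cite{Sm}. Including the variable $\tau$, the map defining (\ref{hom}) is smooth and Fredholm of index one near its compact zero set. Fredholm maps are locally proper, so it is proper on a closed neighbourhood of that set. Suppose that there is no solution at $\tau=1$. The preimage of a small regular value in this neighbourhood is then a compact one-manifold with exactly one boundary point, by Lemma \ref{start}. This is impossible. By Lemma \ref{compact}, a solution at $\tau=1$ is the required cap.
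\end{proof}

\section{Point charges: the compact manifold}

\begin{prop}\label{exist}
Let $\vv$ be balanced. There is a closed connected toric nearly K\"ahler manifold with one non-free orbit for each $v\in\vv$, on which $x$ is a positive multiple of $v$, and with no other non-free orbit. Its volume is comparable to $1/\mathcal V(\vv)$.
\end{prop}

The proof occupies this section. Write $n_v=v/|v|$. Apply to $\Lambda$ and $\vv$ an element of $SL(3,\R)$ that minimises $\sum|v|$, and then a dilation. This arranges that $\sum|v|\,n_v\otimes n_v=\frac23I$. Let $f_j$ be the smoothing of the measure
\[ \tfrac12\sum_{v\in\vv}|v|\,\delta_{n_v} \]
by the heat kernel of $S^2$ at time $1/j$. Each $f_j$ satisfies the hypotheses of Proposition \ref{smooth}, and $f_j\to0$ smoothly away from the $n_v$.

Take caps with charges $f_j$, and translate their centres to the origin. By Proposition \ref{est}, a subsequence converges to a solution $u$ on a body $K$ satisfying (i)--(iii). On $\ep\ge0$ the convergence is smooth away from the points $p_v=(0,n_v)$. Away from these points the limit has $h_\ep=\ell_\ep=z_\ep=0$ on $\ep=0$. The even extensions therefore solve (\ref{E1})--(\ref{E3}) across $\ep=0$, and are smooth by the Schauder iteration.

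Let $B\cong S^3$ be the double of $K$, with $\ep$ of opposite signs on the two halves and with coordinates $(\ep,n)$ on the collar. Let $B_0$ be the complement of the points $p_v$.

\begin{lemm}\label{bundle}
There is a principal $T$-bundle $M_0\to B_0$ with a smooth invariant nearly K\"ahler structure, given by Proposition \ref{local} where $\ep\ne0$.
\end{lemm}

\begin{proof}
Let $\chi(\ep)$ be a cut-off supported in the collar and equal to $1$ near $0$. By Lemma \ref{conn}, the form $F-d(\chi\Theta)$ is smooth and closed on $B_0$, and equals $F'$ near $\ep=0$.

Let $U$ be a small disc about $n_v$, and orient $[-\eta,\eta]\times U$ by $d\ep\wedge dA$. The form $F'$ is odd under the reflection in $\ep$. So its period on the boundary of this box is twice its integral over the upper half of that boundary. For the approximating caps, Stokes' theorem shows that the latter integral is $-\int_Uf_j\,n\,dA$, which tends to $-v/2$. The period is thus $-v\in\Lambda$.

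These spheres generate $H_2(B_0)$. Hence $F-d(\chi\Theta)$ is the curvature of a connection $\theta'$ on a principal $T$-bundle. Apply Proposition \ref{local} with $\vartheta=\theta'+\chi\Theta$. By (\ref{C}), (\ref{gB}) and Lemma \ref{conn}, $g$ and $\omega$ extend smoothly across $\ep=0$, with $g$ positive definite. The nearly K\"ahler equations persist by continuity.
\end{proof}

Fix $v$. Take coordinates centred at $p_v$, consisting of $\ep/4$ and two coordinates on $S^2$, in which $g_0(p_v)$ is Euclidean. Let $r$ be the Euclidean distance to $p_v$. We say that a tensor is $O_*(r^\sigma)$ if its derivatives of order $j$ are $O(r^{\sigma-j-\eta})$ for all $j\ge0$ and $\eta>0$.

\begin{lemm}\label{asym}
We have $\partial\ell=O_*(1)$, $\partial^3h=O_*(1)$ and
\[ z=\frac mr+O_*(1),\qquad F'=x(p_v)\,{*d\frac mr}+O_*(r^{-1}), \]
where $4\pi m\,x(p_v)=v$. In particular $m>0$.
\end{lemm}

\begin{proof}
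Rescale a ball of radius $r/2$, at distance $r$ from $p_v$, to unit size. On it consider
\[ rz,\qquad r^{-1}(\ell-\text{its value at the centre}),\qquad r^{-3}(h-\text{its 2-jet at the centre}). \]
By Proposition \ref{est}(iii) and H\"older's inequality, their norms in $L^q$, $W^{2,q}$ and $W^{3,p}$ are $O(r^{-\eta})$, for every $q<3$, $p<\infty$ and $\eta>0$.

Run Step 5 of Section 3 on this ball. There is now no boundary term. The leading coefficients have bounded H\"older norms, and the quadratic term $\mathcal R$ acquires a factor $r$. Each stage bounds a new norm by a polynomial in the earlier ones. So all norms are $O(r^{-\eta})$ for every $\eta>0$. This says that $z=O_*(r^{-1})$, $\partial\ell=O_*(1)$ and $\partial^3h=O_*(1)$.

The coefficients of $\D$ therefore differ by $O_*(r)$ from those of a multiple of the Euclidean Laplacian. By (\ref{E3}), the Euclidean Laplacian of $z$ is $O_*(r^{-2})$. Subtract its Newtonian potential, which is $O_*(1)$. The remainder is harmonic on a punctured ball and is $O(r^{-1-\eta})$, so it is $m/r$ plus a smooth function.

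By Lemma \ref{conn},
\[ F'=\tfrac49\ell^{-4}z_\ep\,n\,dA-\tfrac14\ell\,d\ep\wedge\nabla z\times d'y+O_*(r^{-1}). \]
Freeze $\ell,W,n$ at $p_v$, diagonalise $W$ and use $\det W=\ell^{-4}$. The two displayed terms become $\ell^{-1}n\,{*dz}$. The period of $F'$ about $p_v$ is therefore $-4\pi m\,x(p_v)$, and we know that it is $-v$.
\end{proof}

\begin{lemm}\label{fill}
The structure extends smoothly after adding, over each $p_v$, a two-dimensional orbit with stabiliser $S^1_v$.
\end{lemm}

\begin{proof}
Complete $v$ to a basis $v,v_1,v_2$ of $\Lambda$; this uses that $v$ is primitive. Over a punctured ball consider the bundle $(\R^4\setminus0)\times T^2$ with the connection
\[ \theta_0=\theta^0v+\theta^1v_1+\theta^2v_2 . \]
Here $\theta^0$ is the Hopf connection with period one and $d\theta^0=\frac1{4\pi}{*d\frac1r}$, and $\theta^1,\theta^2$ are the standard closed forms on $T^2$. By Lemma \ref{asym}, $F'-d\theta_0$ is closed and $O_*(r^{-1})$. Radial integration from $p_v$ gives a primitive which is $O_*(1)$. We may therefore identify $M_0$ with this bundle so that $\theta'-\theta_0$, and hence $\theta-\theta_0$, is an $O_*(1)$ form on the base.

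The metric is
\[ g=z\,g_0+z^{-1}(e\cdot\theta)^2+\ell W(\theta,\theta). \]
We compare it with
\[ g_1=\frac mr\,g_0(p_v)+\frac rm(4\pi m\,\theta^0)^2+(\ell W)(p_v)(\theta_0,\theta_0). \]
Since $W(p_v)$ has kernel $\R v$, this is a flat metric on $\R^4\times T^2$, written in Gibbons--Hawking form. The radius in $\R^4$ is $\varrho=2\sqrt{mr}$.

In Cartesian coordinates on $\R^4\times T^2$, the differentials of the base coordinates are $O_*(\varrho)$ and $\theta^0=O_*(\varrho^{-1})$. As $\nabla\ell\perp n$, we have $e\cdot v=4\pi m+O_*(r)$. Consequently $e\cdot\theta=4\pi m\,\theta^0+O_*(1)$. Likewise the projection of $\theta$ to $n^\perp$ differs by $O_*(\varrho)$ from that of $\theta_0$ to $v^\perp$. Hence
\[ g-g_1=O_*(\varrho). \]
So $g$ extends over $\{0\}\times T^2$ as a metric of class $W^{1,p}$ for every $p<\infty$.

This set has codimension four, so a cut-off argument shows that $\mathrm{Ric}=5g$ holds weakly across it. In harmonic coordinates the metric is therefore smooth (\cite{DK}; see \cite[Ch.~3, \S9]{Ta} for this regularity class). These coordinates define a smooth structure extending that of $M_0$. The torus acts by isometries, hence smoothly, and the new orbit is a smooth submanifold.

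Finally, on $M_0$ the Levi-Civita connection $\nabla^g$ satisfies
\[ \nabla^g_X\omega=\iota_X\psi^+,\qquad\nabla^g_X\psi^+=-X^\flat\wedge\omega . \]
So $(\omega,\psi^+)$ is a bounded parallel section for a connection on $\bigwedge^2\oplus\bigwedge^3$ that is smooth across the new orbit. It is then parallel across that orbit as a distribution, and hence smooth.
\end{proof}

It remains to estimate the volume, which is $\frac2{27}E\operatorname{covol}(\Lambda)$. By Proposition \ref{est}, $E\asymp1$ for the limit too. Moreover
\[ \operatorname{covol}(\Lambda)\,\mathcal V(\vv)=\sum|v||v'||v''|\,|\det(n_v,n_{v'},n_{v''})| . \]
This is at most $(\sum|v|)^3=8$. By the Cauchy--Binet formula it is at least $\det\sum|v|\,n_v\otimes n_v=(2/3)^3$. This proves Proposition \ref{exist}.

\section{Classification of the actions and proof of the theorems}

The description of the orbit space in the next proposition is due to Dixon \cite{Di}, and the balancing is the zero-tension condition of \cite{MS}. We include a proof because we need the signs.

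\begin{prop}\label{nec}
Let $M$ be a closed connected toric nearly K\"ahler manifold. On each non-free orbit, $x$ is a positive multiple of a primitive vector of $\Lambda$. These vectors are distinct and form a balanced set $\vv$, and $M$ is equivariantly diffeomorphic to $M(\vv)$.
\end{prop}

\begin{proof}
The stabiliser of a point is an abelian subgroup of $SU(3)$ which fixes the complex span of the tangent space to the orbit. That span is not zero, as $SU(3)$ has rank two. If its complex dimension is at least two, the stabiliser is trivial. Otherwise the stabiliser is a circle in $SU(2)$, and the orbit is a $J$-holomorphic two-torus with normal weights $(1,-1)$.

Such orbits are isolated, and $B=M/T$ is a closed three-manifold. On such an orbit $x$ is nonzero and spans the kernel of $(\omega(\xi_i,\xi_j))$, which is the Lie algebra of the stabiliser. This defines the vector $v$, and $\ep=0$ there.

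By (\ref{gram}), $(x,\ep)$ never vanishes. On the cone over the free orbits, with radial coordinate $t$, the differentials of $(t^3x,t^4\ep)$ have the invertible Gram matrix $9\cof C\oplus16\det C$ at $t=1$. Dividing $\R^4\setminus0$ by the weighted dilations, we obtain a map $\Pi:B\to S^3$ that is a local diffeomorphism on the free part.

Let $Z$ be the finite image of the non-free orbits. Then $\Pi^{-1}(Z)$ is countable, and its connected complement covers the simply connected space $S^3\setminus Z$, necessarily with one sheet. A fibre over a point of $Z$ is the nested intersection of the closures of the preimages of punctured balls. It is thus connected and countable, hence a point. So $\Pi$ is a homeomorphism, and the vectors $v$ are distinct.

If $(a,b,v)$ is a positive basis of $\Lambda$, then $\omega(\xi_a,\xi_b)=\det(a,b,x)>0$ on the corresponding orbit. So every tube about a non-free orbit has the same oriented model $T^2\times\C^2$ in such a basis. For a suitable orientation of $B$, the Chern class on the boundary of each tube is therefore $v$. It follows that $\sum v=0$.

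The Chern classes determine the bundle over the complement of the tubes. The gluing of the tubes is unique as well, because orientation preserving diffeomorphisms of $S^2$ are isotopic to the identity and maps $S^2\to T$ are null-homotopic. Finally, removing the non-free orbits does not change $\pi_1$ or $\pi_2$. With $k+4$ denoting their number, the homotopy sequence of the bundle gives
\begin{equation}\label{homotopy}
0\to\pi_2(M)\to\Z^{k+3}\to\Lambda\to\pi_1(M)\to0 ,
\end{equation}
where the middle map has image $\sum\Z v$. (If there were no non-free orbit, $M$ would be $S^3\times T$.) By Myers' theorem $\pi_1(M)$ is finite, so $\vv$ spans $\R^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity is Proposition \ref{nec}. Conversely, given $\vv$, Proposition \ref{exist} provides a toric nearly K\"ahler manifold of the required volume, and Proposition \ref{nec} identifies it with $M(\vv)$.
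\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
By (\ref{homotopy}), $M(\vv)$ is simply connected exactly when $\vv$ generates $\Lambda$. In that case $H_2\cong\Z^k$, so the homology is torsion free. A generic element of $\R^3$ generates a vector field without zeros. Hence the Euler characteristic vanishes and $b_3=2k+2$.

Since $b_1=0$, every class of degree two has an equivariant extension, as does $p_1$. By localisation \cite{AB} with empty fixed set, the cubic form on $H^2$ and the pairing of $H^2$ with $p_1$ both vanish. The manifold is spin, as it has an $SU(3)$-structure. By Wall's theorem \cite{Wa}, closed simply connected spin six-manifolds with torsion-free homology are classified by $H^2$, $b_3$, the cubic form and $p_1$. So $M(\vv)$ is the stated connected sum.

For $k\ge0$ and $j\ge1$, let $\vv_j\subset\Z^3$ consist of the standard basis, the vectors $(ij,1,0)$ for $1\le i\le k$, and the negative of the sum of all these. The last vector has third coordinate $-1$, so it is primitive. Thus $\vv_j$ is balanced, has $k+4$ elements and generates $\Z^3$. If $k\ge1$ then $\mathcal V(\vv_j)\ge j$, so the volumes given by Theorem \ref{main} tend to zero. All the metrics have scalar curvature $30$, so infinitely many of them are pairwise non-homothetic.
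\end{proof}

\end{document}
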